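\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Compact $G_2$-manifolds from ALG building blocks,\\ and an example with $b^3=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct compact $7$-manifolds with holonomy $G_2$ by gluing ALG Calabi-Yau $3$-folds, along a link, into a flat bundle of tori or $K3$ surfaces over a Euclidean cone $3$-manifold. This answers a question of Y.~Wang. The cone angles need not have the form $2\pi/n$, so the construction goes beyond the resolution of orbifolds.

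As an application, there is a compact simply connected manifold with holonomy $G_2$ and Betti numbers $b^2=1$, $b^3=2$. The smallest value of $b^3$ previously known to us is $4$, and $2$ is the least possible value for a metric that has any deformation besides scaling. We also obtain a simply connected projective Calabi-Yau $3$-fold with $h^{1,1}=h^{2,1}=1$.

Both examples lie over a branched cover of the figure-eight knot with cone angle $4\pi/3$. Their Betti numbers are small because the building block contributes no rational cohomology of its own.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}

The compact manifolds with holonomy $G_2$ in the literature come from gluing. Joyce \cite{Joyce} resolves flat orbifolds. Kovalev \cite{Kovalev}, Corti-Haskins-Nordstr\"om-Pacini \cite{CHNP} and Nordstr\"om \cite{Nordstrom} join two asymptotically cylindrical pieces. Joyce-Karigiannis \cite{JK} resolve $A_1$-singularities along an associative submanifold, and Chiu-Platt-Spicer \cite{CPS} have recently found further inputs for their method.

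Wang \cite{Wang} constructed ALG Ricci-flat K\"ahler metrics on crepant resolutions of $(\C\times K3)/\Z_n$. He asked whether such $3$-folds can be the building blocks of a connected sum construction of $G_2$-manifolds. We give such a construction. The blocks are attached along the components of a link in a flat $3$-dimensional base, and we allow more general blocks than those of \cite{Wang}.

\begin{Def}\label{Def intro}
A \emph{gluing configuration} consists of the following data, made precise in Definition \ref{Def config}.
\begin{enumerate}
\item A closed Euclidean cone $3$-manifold $B$, singular along a link $L$, with cone angle $2\pi\beta_j$ along the component $L_j$.
\item A flat bundle $M^\circ\to B\setminus L$ of hyper-K\"ahler $4$-tori or $K3$ surfaces. Its monodromy rotates the three K\"ahler forms in the same way as the holonomy of $B\setminus L$ rotates the tangent space.
\item For each $j$, an ALG Calabi-Yau $3$-fold $X_j$ of angle $2\pi\beta_j$ with Schwartz decay, and an automorphism of $X_j$ whose mapping torus is asymptotic to the part of $M^\circ$ around $L_j$.
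\end{enumerate}
Filling in these mapping tori turns $M^\circ$ into a closed $7$-manifold $M$.
\end{Def}

\begin{thm}\label{Thm gluing}
For every gluing configuration and every large $T$, the manifold $M$ carries a torsion-free $G_2$-structure. Its metric $g_T$ has holonomy $G_2$ if and only if $\pi_1(M)$ is finite.

As $T\to\infty$, the spaces $(M,T^{-2}g_T)$ converge to $B$ in the Gromov-Hausdorff sense. With base points in the $j$-th block, the spaces $(M,g_T)$ converge to $\R\times X_j$.
\end{thm}

Our main result is the following application.

\begin{thm}\label{Thm small}
There is a compact simply connected $7$-manifold with holonomy $G_2$ and
$$b^2=1,\qquad b^3=2.$$
It has a free isometric action of $\Z_5$, and the quotient has the same Betti numbers.
\end{thm}

\begin{rmk}
The moduli space of holonomy $G_2$ metrics on a compact manifold is smooth of dimension $b^3$, and one of these dimensions is scaling. In Theorem \ref{Thm small} the moduli space of unit volume metrics is therefore one-dimensional. Joyce's examples \cite[Chapter 12]{Joyce} have $4\leq b^3\leq 215$, and we know of no smaller value in later work.

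We do not decide whether a rigid example, with $b^3=1$, exists. Theorem \ref{Thm gluing} cannot give one, because $T$ changes the shape of the metric.
\end{rmk}

The same base with a different torus bundle gives holonomy $SU(3)$.

\begin{cor}\label{Cor CY}
There is a simply connected projective Calabi-Yau $3$-fold with $h^{1,1}=h^{2,1}=1$. It has a free holomorphic action of $\Z_5$.
\end{cor}

Calabi-Yau $3$-folds with these Hodge numbers were first found by Braun \cite{Braun}; see also \cite{CCM}. His examples have fundamental groups of order $24$. Lee \cite{Lee} surveys further examples with these Hodge numbers in the context of smoothing normal crossing varieties. We have not compared them with ours.

The blocks of \cite{Wang} can also be used as they stand.

\begin{cor}\label{Cor K3}
There is a compact simply connected manifold with holonomy $G_2$ and $(b^2,b^3)=(10,13)$, obtained by gluing an ALG crepant resolution of $(\C\times K3)/\Z_3$ along the figure-eight knot.
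\end{cor}

Several earlier ideas lie behind the construction. The picture of a $G_2$-manifold fibred over a $3$-manifold, with singular fibres over a link, is Donaldson's \cite{Donaldson}. Resolutions of $(T^3\times K3)/\Gamma$ with $A_1$-singularities appear in \cite{JK}. ALG surfaces whose angle is not of the form $2\pi/n$ were constructed by Hein \cite{HeinJAMS}, and Chen-Viaclovsky-Zhang \cite{CVZ} glued ALG surfaces into collapsing elliptic $K3$ surfaces. Our perturbation step is Joyce's existence theorem. What we add is the use of cone $3$-manifolds that are not orbifolds, and the examples this makes possible.

\subsection{Exponential decay}

We need blocks of general angle with prescribed symmetries. The model ends $\E(\beta,\sigma)$, their forms $\omega_0,\Omega_0$ and their symmetries are defined in Section \ref{sect setup main}.

\begin{prop}\label{prop blocks}
Let $X$ be a complex manifold of dimension $d\geq2$ whose end is biholomorphic to that of $\E(\beta,\sigma)$. Suppose that
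\begin{itemize}
\item $\Omega_0$ extends to a nowhere vanishing holomorphic $d$-form $\Omega$ on $X$;
\item $X$ has a K\"ahler form $\omega'$ that equals $\omega_0+\ddb\phi$ on the end, for some smooth real function $\phi$;
\item a finite group $H$ acts holomorphically on $X$, preserves $\omega'$, and acts on the end by model symmetries.
\end{itemize}
Then there are an $H$-invariant K\"ahler form $\omega$ and a number $\gamma>0$ such that $(\omega,\Omega)$ is Calabi-Yau and $|\nabla^k(\omega-\omega_0)|\leq C_ke^{-\gamma r}$ for every $k$.
\end{prop}

The existence part follows Tian-Yau \cite{TY}, Hein \cite{HeinJAMS} and Wang \cite{Wang}. The estimate improves the Schwartz decay of \cite{Wang} to exponential decay.

\subsection{Representative examples}
\subsubsection{Cone angle $2\pi/3$}
The $3$-sphere has a Euclidean cone metric with angle $2\pi/3$ along the figure-eight knot. Its linear holonomy is the tetrahedral group $A_4$. A hyper-K\"ahler $K3$ surface with an action of $A_4$ then gives Corollary \ref{Cor K3}.

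\subsubsection{Cone angle $4\pi/3$}
The double branched cover of the figure-eight knot is the lens space $L(5,2)$, which inherits the cone angle $4\pi/3$. Its universal cover is $S^3$, singular along a link with five components. The fibre is a quaternionic torus, and the block is
$$\big(E_1\times\{\xi_1^3+\xi_2^3=z\,\xi_0^3\}\big)/\Z_3,$$
where $E_1$ is an elliptic curve and the surface lies in $\mathbb{P}^2\times\C$. Two choices of monodromy give Theorem \ref{Thm small} and Corollary \ref{Cor CY}.

\subsection{Sketch of the proof}

Step 1: The blocks. We solve the Monge-Amp\`ere equation starting from an ansatz that equals the model near infinity. Every nonlinear term contains a factor with zero fibre average, so the spectral gap of the fibre gives exponential decay.

Step 2: The gluing. We dilate the base by $T$ and keep the fibres and blocks fixed. Cutting off at distance comparable to $T$ creates torsion smaller than every power of $1/T$, which Joyce's theorem removes.

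Step 3: The topology. The central fibre of the cubic surface above consists of three concurrent lines. The lattice of our torus does not split under the monodromy, and this forces the quotient by $\Z_3$, which permutes the lines. Hence the block has no rational cohomology beyond the monodromy invariants of the fibre. The Betti numbers then reduce to twisted cohomology of the knot group, which we compute by hand.

\medskip
Organization: Section \ref{sect setup} contains the definitions and the quoted theorems. Section \ref{sect decay} proves the decay estimate. Section \ref{sect gluing} proves Proposition \ref{prop blocks} and Theorem \ref{Thm gluing}. Section \ref{sect knot} builds the configurations, and Section \ref{sect top} computes their topology. The twisted cohomology is computed in the Appendix.

\section{Setup}\label{sect setup}
\subsection{For the main theorem}\label{sect setup main}

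\emph{Model ends.} Let $(Y,\omega_Y)$ be a closed connected Ricci-flat K\"ahler manifold of complex dimension $d-1$, with a parallel holomorphic volume form $\Omega_Y$. Let $\beta>0$, and let $\sigma$ be a holomorphic isometry with $\sigma^*\Omega_Y=e^{-2\pi i\beta}\Omega_Y$. Put
$$\E(\beta,\sigma)=\big((0,\infty)\times\R\times Y\big)\big/\ (r,\theta,y)\sim(r,\theta+2\pi\beta,\sigma y).$$
With the local coordinate $w=re^{i\theta}$, the forms
$$\omega_0=\tfrac i2dw\wedge d\overline w+\omega_Y,\qquad \Omega_0=dw\wedge\Omega_Y$$
descend to $\E(\beta,\sigma)$. A \emph{model symmetry} is a map induced by $(r,\theta,y)\mapsto(r,\theta+\vartheta,\kappa y)$, where $\kappa$ is a holomorphic isometry commuting with $\sigma$.

A connected manifold \emph{has the end of} $\E(\beta,\sigma)$ if it is the union of $\{r\geq r_0\}$ and a compact manifold with boundary. A K\"ahler form $\omega$ and a holomorphic volume form $\Omega$ on it are \emph{Calabi-Yau} if $\omega^d$ is the same constant multiple of $\Omega\wedge\overline\Omega$ as in the model. They are \emph{ALG with Schwartz decay} if all derivatives of $\omega-\omega_0$ and $\Omega-\Omega_0$ are $O(r^{-N})$ for every $N$.

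\medskip
\emph{Fibres.} Now let $Y$ be a hyper-K\"ahler $4$-torus or $K3$ surface. Identify $\R^3$ with the parallel self-dual forms by a map $v\mapsto\omega_v$. We normalize it so that, for each oriented orthonormal frame $e_1,e_2,e_3$, the form $\omega_Y=\omega_{e_1}$ is a K\"ahler form of the metric and $\Omega_Y=\omega_{e_2}-i\omega_{e_3}$ is holomorphic for the same complex structure. An orientation preserving isometry $g$ of $Y$ determines $R(g)\in SO(3)$ by $g^*\omega_{R(g)v}=\omega_v$. The form
\begin{equation}\label{equ phi0}
\varphi_0=dx_1\wedge dx_2\wedge dx_3+\sum_{a=1}^3dx_a\wedge\omega_{e_a}
\end{equation}
is a torsion-free $G_2$-structure on $\R^3\times Y$. It is preserved by $(A,g)$ whenever $A$ is a Euclidean motion with linear part $R(g)$.

\begin{Def}\label{Def config}
A gluing configuration consists of the following.
\begin{enumerate}
\item A closed connected oriented $3$-manifold $B$, a link $L=\bigcup L_j$, and a flat metric on $B\setminus L$. A punctured neighbourhood of $L_j$ is the quotient of $\{(s,r,\theta)\in\R\times(0,\varepsilon)\times\R\}$, with metric $ds^2+dr^2+r^2d\theta^2$, by a meridian and a longitude
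$$m_j:\theta\mapsto\theta+2\pi\beta_j,\qquad l_j:(s,\theta)\mapsto(s+\ell_j,\theta+\vartheta_j),\quad \ell_j\neq0.$$
\item A homomorphism $\rho:\pi_1(B\setminus L)\to\operatorname{Isom}^+(Y)$ such that $R\circ\rho$ is the linear holonomy of the flat metric. We put
$$M^\circ=(\widetilde{B\setminus L}\times Y)/\pi_1(B\setminus L).$$
In a frame with $e_1=\partial_s$, the maps $\sigma_j=\rho(m_j)$ and $\kappa_j=\rho(l_j)$ are holomorphic. They multiply $\Omega_Y$ by $e^{-2\pi i\beta_j}$ and $e^{-i\vartheta_j}$.
\item For each $j$, a Calabi-Yau $3$-fold $(X_j,\omega_j,\Omega_j)$ with the end of $\E(\beta_j,\sigma_j)$ and Schwartz decay, together with a diffeomorphism $\tau_j$. This map preserves $\omega_j$ and $\Omega_j$, and on the end it is the model symmetry given by $(\vartheta_j,\kappa_j)$.
\end{enumerate}
Dilate $B$ by a large factor $T$. The part $\{r_0<r<\varepsilon T\}$ of $M^\circ$ around $L_j$ is then identified with the same part of
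\begin{equation}\label{equ mapping torus}
(\R\times X_j)\big/\ (s,x)\sim(s+T\ell_j,\tau_jx).
\end{equation}
We obtain $M$ by replacing the part $\{r\leq r_0\}$ of $M^\circ$ by the corresponding compact part of \eqref{equ mapping torus}, for every $j$. Its diffeomorphism type does not depend on $T$.
\end{Def}

\subsection{For the Monge-Amp\`ere and $G_2$ equations}

The first quoted result is a special case of \cite[Theorem 1.1]{TY}; see also \cite[Proposition 4.1]{HeinThesis}.

\begin{thm}[Tian-Yau]\label{thm TY}
Let $(X,\widehat\omega)$ be a K\"ahler manifold whose end is isomorphic to that of $(\E(\beta,\sigma),\omega_0)$. Let $f$ be smooth and compactly supported, with $\int_X(e^f-1)\widehat\omega^d=0$. Then there is a smooth function $u$, bounded together with all its derivatives, such that $\widehat\omega+\ddb u$ is uniformly equivalent to $\widehat\omega$ and
$$(\widehat\omega+\ddb u)^d=e^f\widehat\omega^d.$$
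\end{thm}

The second is \cite[Theorem 11.6.1]{Joyce}, in the formulation of \cite[Section 2.3]{JK}.

\begin{thm}[Joyce]\label{thm Joyce}
Given $K>0$, there are $\lambda_0,K'>0$ such that the following holds for $0<\lambda\leq\lambda_0$. Let $\varphi$ be a closed $G_2$-structure on a compact $7$-manifold, and let $\Psi$ be a closed $4$-form. Suppose that
$$\|*\varphi-\Psi\|_{C^0}\leq K\lambda^{1/2},\qquad\|*\varphi-\Psi\|_{L^2}\leq K\lambda^4,\qquad\|d(*\varphi-\Psi)\|_{L^{14}}\leq K.$$
Suppose also that the injectivity radius is at least $\lambda/K$ and the curvature is bounded by $K\lambda^{-2}$. Then there is a torsion-free $G_2$-structure $\widetilde\varphi$ with $\|\widetilde\varphi-\varphi\|_{C^0}\leq K'\lambda^{1/2}$.
\end{thm}

A compact torsion-free $G_2$-manifold has holonomy $G_2$ exactly when its fundamental group is finite \cite[Proposition 10.2.2]{Joyce}.

\subsection{Other terms and conventions}

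We write $\zeta=e^{2\pi i/3}$ and $[a,b]=aba^{-1}b^{-1}$. The quaternion units are $\qi,\qj,\qk$, and $\Ad(a)p=apa^{-1}$. Cohomology has real coefficients unless others are shown. Constants $C$ may change from line to line.

\section{Exponential decay assuming an isotrivial ansatz}\label{sect decay}

In this section $\widehat\omega$, $f$ and $u$ are as in Theorem \ref{thm TY}.

\subsection{Preliminary}

\begin{lem}\label{lem energy}
The solution $u$ is unique up to a constant, and $|\nabla^2u|\to0$ at infinity.
\end{lem}

\begin{proof}
Let $\omega_2=\omega_1+\ddb v$, where $v$ is bounded and both K\"ahler forms are uniformly equivalent to $\widehat\omega$. Then
$$\ddb v\wedge\sum_{k=0}^{d-1}\omega_1^k\wedge\omega_2^{d-1-k}=\omega_2^d-\omega_1^d.$$
Multiply by $\chi^2v$, where $\chi$ is a compactly supported cutoff, and integrate by parts. The Cauchy-Schwarz inequality gives
$$\int\chi^2|dv|^2\leq C\sup v^2\int|d\chi|^2+C\sup|v|\int|\omega_2^d-\omega_1^d|.$$
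The volume growth is quadratic, so logarithmic cutoffs exhaust $X$ with $\int|d\chi|^2\to0$. Applied to two solutions, the inequality gives uniqueness. Applied to $\omega_1=\widehat\omega$ and $v=u$, it gives $du\in L^2$. Since all derivatives of $u$ are bounded, interpolation on unit balls shows that $\nabla^2u\to0$.
\end{proof}

\subsection{Proof of the decay}

\begin{lem}\label{lem decay}
There is $\gamma>0$ such that every derivative of $\ddb u$ is $O(e^{-\gamma r})$.
\end{lem}

\begin{proof}
Work on $\{r\geq R\}$, where $R\geq1$ is so large that $\widehat\omega=\omega_0$ and $f=0$ there. A bar denotes the average over the fibres $Y$. Write $u=\overline u+v$.

The equation has the form $\Delta u=Q$, where $Q$ is a linear combination of the functions $(\ddb u)^k\wedge\omega_0^{d-k}/\omega_0^d$ with $k\geq2$. The base has complex dimension one, so $(\ddb\overline u)^2=0$. Hence every term of $Q$ contains a factor $\ddb v$. By Lemma \ref{lem energy},
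\begin{equation}\label{equ split}
\Delta\overline u=\overline Q,\qquad\Delta v=Q-\overline Q,\qquad|Q|\leq\delta(R)|\nabla^2v|,
\end{equation}
where $\delta(R)\to0$ as $R\to\infty$.

Let $h\in W^{2,2}$ have zero fibre averages and be supported in $\{r\geq R\}$. If $\lambda_1$ is the first positive eigenvalue of $Y$, then
$$\lambda_1\|h\|_{L^2}^2\leq\|\nabla h\|_{L^2}^2\leq\|h\|_{L^2}\|\Delta h\|_{L^2}.$$
The model is Ricci-flat, so $\|\nabla^2h\|_{L^2}=\|\Delta h\|_{L^2}$. Therefore
\begin{equation}\label{equ gap}
\|h\|_{W^{2,2}}\leq C\|\Delta h\|_{L^2},
\end{equation}
with $C$ independent of $R$.

Let $\chi(r)$ vanish near $\{r\leq R\}$ and equal $1$ for $r\geq R+1$. For $0<\gamma\leq\frac12$ and large $N$, put
$$\phi_N=\chi(r)\exp\Big(2\gamma\big(N-\sqrt{1+(r-N)^2}\big)\Big).$$
This weight decays exponentially, so $\phi_Nv\in W^{2,2}$. On $\{r\geq R+1\}$ it satisfies $|\nabla\phi_N|+|\nabla^2\phi_N|\leq C\gamma\phi_N$. On $\{r\leq R+1\}$ it is bounded in $C^2$ independently of $N$. Also $\|\phi_N(Q-\overline Q)\|_{L^2}\leq\|\phi_NQ\|_{L^2}$. Applying \eqref{equ gap} to $\phi_Nv$ and using \eqref{equ split}, we find
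$$\|\phi_Nv\|_{W^{2,2}}\leq C\big(\delta(R)+\gamma\big)\|\phi_Nv\|_{W^{2,2}}+C_R.$$
Here $C$ is independent of $R,\gamma,N$, and $C_R$ is independent of $N$. Fix $R$ large and $\gamma$ small, absorb the first term, and let $N\to\infty$. This gives $e^{2\gamma r}v\in L^2$.

Interpolating with the bounds on all derivatives of $v$, we get $|\nabla^kv|\leq C_ke^{-\gamma r}$ for every $k$. The same estimates then hold for $Q$, and hence for $\ddb\overline u=\frac14\overline Q\,i\,dw\wedge d\overline w$.
\end{proof}

\section{Ansatz, gluing, and proof of Theorem \ref{Thm gluing}}\label{sect gluing}
\subsection{The ansatz}

The two bump form corrections below are those of \cite{HeinJAMS,HHN,Wang}.

\begin{proof}[Proof of Proposition \ref{prop blocks}]
By averaging, we may assume that $\phi$ is $H$-invariant. Let $\chi(r)$ increase from $0$ to $1$ across an annulus in the end. The form $\omega'-\ddb(\chi\phi)$ equals $\omega'$ inside the annulus and $\omega_0$ outside it. Its restriction to a fibre over the annulus is that of $(1-\chi)\omega'+\chi\omega_0$, which is positive.

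Add a large multiple of $b(r)\frac i2dw\wedge d\overline w$, where $b\geq0$ is compactly supported in the end and equals $1$ on the annulus. The result is an $H$-invariant K\"ahler form that equals $\omega_0$ near infinity.

Next add $c\,b'(r)\frac i2dw\wedge d\overline w$, where $0\leq b'\leq1$ is a cutoff with compact support in the region where the form equals $\omega_0$. For $|c|<1$ the form stays positive, and its top power changes by $c\,b'\omega_0^d$. Since $\int b'\omega_0^d$ can be arbitrarily large, this adjusts the total volume by any prescribed finite amount.

We thus obtain an invariant K\"ahler form $\widehat\omega$ for which the Calabi-Yau condition takes the form of the equation in Theorem \ref{thm TY}, with $\int(e^f-1)\widehat\omega^d=0$. The group $H$ preserves $\Omega\wedge\overline\Omega$ on the end, hence everywhere by analyticity. So $f$ is invariant. The form $\omega=\widehat\omega+\ddb u$ is invariant by Lemma \ref{lem energy}, and it decays as claimed by Lemma \ref{lem decay}.
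\end{proof}

\subsection{The gluing}

\begin{proof}[Proof of Theorem \ref{Thm gluing}]
Step 1: The pieces. After dilating $B$ by $T$, the form \eqref{equ phi0} descends to $M^\circ$. Near $L_j$, with $x_1=s$ and $x_2+ix_3=w$, it reads $\varphi_0=ds\wedge\omega_0+\operatorname{Re}\Omega_0$. The mapping torus \eqref{equ mapping torus} has the torsion-free structure
$$\varphi_j=ds\wedge\omega_j+\operatorname{Re}\Omega_j,\qquad *\varphi_j=\tfrac12\omega_j^2-ds\wedge\operatorname{Im}\Omega_j.$$
On the end, $\varphi_j-\varphi_0$ and $*\varphi_j-*\varphi_0$ are closed and have Schwartz decay.

Step 2: Primitives. Let $\Phi_a$ be the map $r\mapsto r+a$. For a closed form $\alpha$ on the end with Schwartz decay, put
$$I\alpha=-\int_0^\infty\Phi_a^*(\iota_{\partial_r}\alpha)\,da.$$
The effect of $\Phi_a^*$ on each $C^k$ norm is bounded by a polynomial in $a$. So $I\alpha$ has Schwartz decay, and Cartan's formula gives $dI\alpha=\alpha$. The operator $I$ commutes with model symmetries and with translation in $s$. It therefore descends to the mapping torus, with bounds independent of $T$.

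Step 3: The approximate solution. Let $\chi$ be a function of $r/T$ that equals $1$ for $r\leq\varepsilon T/4$ and $0$ for $r\geq\varepsilon T/2$. On the $j$-th neck set
$$\varphi_T=\varphi_0+d\big(\chi\,I(\varphi_j-\varphi_0)\big),\qquad \Psi_T=*\varphi_0+d\big(\chi\,I(*\varphi_j-*\varphi_0)\big).$$
These extend to closed forms on $M$, by $(\varphi_j,*\varphi_j)$ on the inside and $(\varphi_0,*\varphi_0)$ on the outside.

In the transition regions they differ from $(\varphi_0,*\varphi_0)$ by $O(T^{-N})$ in every $C^k$ norm, for every $N$. Hence $\varphi_T$ is a $G_2$-structure for large $T$. The form $*\varphi_T-\Psi_T$ is $O(T^{-N})$ in $C^1$ and is supported on a set of volume $O(T^3)$. The blocks have bounded geometry, and away from them $M$ is locally the product of a large Euclidean ball with $Y$. So the curvature is bounded above and the injectivity radius is bounded below, uniformly in $T$.

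Step 4: Perturbation. Put $\lambda=1/T$. The forms $\lambda^3\varphi_T$ and $\lambda^4\Psi_T$ satisfy the hypotheses of Theorem \ref{thm Joyce} with a fixed $K$, since all three error norms are $O(\lambda^N)$ for every $N$. Scaling back, we obtain a torsion-free structure at $C^0$ distance $O(T^{-1/2})$ from $\varphi_T$.

The two convergence statements hold for the metrics of $\varphi_T$ by construction. They therefore hold for $g_T$. The holonomy statement is the criterion quoted after Theorem \ref{thm Joyce}.
\end{proof}

\section{Configurations over the figure-eight knot}\label{sect knot}
\subsection{The base}

The figure-eight knot is fibred, and its group is
$$\pi=\langle x,y,t\mid txt^{-1}=xyx,\ \ tyt^{-1}=yx\rangle=F\rtimes\langle t\rangle.$$
Here $F=[\pi,\pi]$ is free on $x,y$. The element $t$ is a meridian, and $l=[x,y]$ is a longitude commuting with $t$. Let $\deg:\pi\to\Z$ be the abelianization, with $\deg t=1$.

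The orbifold with underlying space $S^3$ and isotropy $\Z_3$ along this knot is Euclidean. It is the quotient of $\R^3$ by the crystallographic group $P2_13$, whose point group is $A_4$; see \cite{Dunbar}. Call this cone manifold $O$.

Put $q=\frac12(-1+\qi+\qj+\qk)$. Then $q^3=1$, $q\qi q^{-1}=\qk$ and $q\qj q^{-1}=\qi$. So
$$\eta(x)=\qj,\qquad\eta(y)=\qi,\qquad\eta(t)=q$$
defines a homomorphism from $\pi$ to the unit quaternions, with $\eta(l)=-1$.

We may take the linear holonomy of $O$ to be $\Ad\eta$ on $\R^3=\operatorname{Im}\HH$. Indeed, a surjection $\pi\to A_4$ sends $x,y$ to distinct involutions. After conjugation in $S_4\subset SO(3)$, these are $\Ad\qj$ and $\Ad\qi$. The relations then determine the image of $t$ modulo the Klein four-group, and the four possibilities are conjugate under that group.

In particular, the holonomy of $l$ is a nonzero translation along the axis of $t$. In the notation of Definition \ref{Def config}, this means that $\vartheta=2\pi k$ for some integer $k$.

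Let $B_1=L(5,2)$ be the double branched cover of $O$. It is a Euclidean cone manifold with angle $4\pi/3$ along a knot $L_1$, and
$$\Pi:=\pi_1(B_1\setminus L_1)=F\rtimes\langle m\rangle,\qquad m=t^2.$$
Its meridian is $m$, and $l$ is still a longitude. Let $B_5=S^3$ be the universal cover of $B_1$, and let $\Pi'\subset\Pi$ be the corresponding normal subgroup of index $5$.

\subsection{Two torus bundles}

Consider the lattices
\begin{align*}
\Lambda&=\{a+b\qi+c\qj+e\qk:\ a,b,c,e\in\Z,\ a+b+c+e\text{ even}\},\\
\Lambda'&=\Z\oplus D_3,\qquad\text{where }D_3=\Lambda\cap\operatorname{Im}\HH.
\end{align*}
The lattice $\Lambda$ is the two-sided ideal generated by $1+\qi$ in the Hurwitz order. It is therefore preserved by left and right multiplication by $\qi,\qj,q$. For $g\in\Pi$, define
\begin{align}
\rho(g)p&=\eta(g)\,p\,q^{-\deg g}&&\text{on }Y=\HH/\Lambda,\label{equ rho}\\
\rho'(g)p&=\eta(g)\,p\,\eta(g)^{-1}&&\text{on }Y'=\HH/\Lambda'.\label{equ rho prime}
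\end{align}
Both tori get their complex structures from left multiplication by unit imaginary quaternions. Then $R\circ\rho=R\circ\rho'=\Ad\eta$, as Definition \ref{Def config} requires. In both cases the meridian acts by $\sigma=\Ad q^2$. The longitude acts by $-1$ on $Y$ and trivially on $Y'$.

The fixed plane of $\sigma$ is $P_1=\operatorname{span}(1,\qi+\qj+\qk)$. Put $P_2=P_1^\perp$. Both planes are complex lines for the complex structure given by the axis of $t$. Let $\Lambda_a$ be the intersection of the lattice in question with $P_a$, and put $E_a=P_a/\Lambda_a$. In both cases
$$\Lambda_2=\Z(\qi-\qj)\oplus\Z(\qj-\qk).$$
The covolumes of $\Lambda_1$, $\Lambda_2$ and the full lattice are $2\sqrt3$, $\sqrt3$ and $2$. So $\Lambda_1\oplus\Lambda_2$ has index $3$, and each torus has the form
\begin{equation}\label{equ nonsplit}
(E_1\times E_2)/\Z_3.
\end{equation}
A generator of $\Z_3$ translates by
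$$\qi+\qj=\tfrac23(\qi+\qj+\qk)+\tfrac13(\qi+\qj-2\qk).$$
It acts freely on each factor. Its component in $E_2$ is fixed by $\sigma$, because $\sigma-1$ maps the full lattice into $\Lambda_2$.

\subsection{The block of angle $4\pi/3$}

Let
$$Z=\{([\xi_0:\xi_1:\xi_2],z)\in\mathbb{P}^2\times\C:\ \xi_1^3+\xi_2^3=z\,\xi_0^3\}.$$
This surface is smooth. The chart $\xi_0=1$ is a Zariski open copy of $\C^2$, so $Z$ is simply connected. By adjunction, $\Omega_Z=d\xi_1\wedge d\xi_2$ extends from this chart to a nowhere vanishing holomorphic form. The fibre over $z=0$ is a union of three concurrent lines.

The surface has the automorphisms
\begin{align*}
\mu:&\ ([\xi_0:\xi_1:\xi_2],z)\mapsto([\xi_0:\zeta\xi_1:\zeta^2\xi_2],z),\\
\iota:&\ ([\xi_0:\xi_1:\xi_2],z)\mapsto([\xi_0:\xi_2:\xi_1],z),\\
\nu:&\ ([\xi_0:\xi_1:\xi_2],z)\mapsto([-\xi_0:\xi_1:\xi_2],-z).
\end{align*}
They generate a group $H\cong S_3\times\Z_2$. The maps $\mu$ and $\nu$ preserve $\Omega_Z$, and $\iota$ changes its sign.

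\begin{lem}\label{lem Z}
The set $\{z\neq0\}\subset Z$ is the model $\E(2/3,\sigma)$ with fibre $E_2$. In this model, $\mu$ is translation by a nonzero $\sigma$-fixed point of $E_2$, the map $\iota$ is $-1$ on $E_2$, and $\nu$ is $\theta\mapsto\theta+2\pi$. The surface $Z$ has an $H$-invariant Calabi-Yau metric that converges exponentially to the model.
\end{lem}

\begin{proof}
Let $E=\{a_1^3+a_2^3=a_0^3\}$, with origin $[0:1:-1]$. The map
$$\C^*\times E\to Z,\qquad(v,[a])\mapsto([a_0:va_1:va_2],v^3)$$
identifies $\{z\neq0\}$ with the quotient by $(v,[a])\mapsto(\zeta v,\sigma_E[a])$, where $\sigma_E[a]=[\zeta a_0:a_1:a_2]$.

In the chart $a_0=1$, the form $\Omega_Z$ pulls back to $v\,dv\wedge\alpha$, where $\alpha=a_1da_2-a_2da_1$ is a holomorphic $1$-form on $E$. We have $\sigma_E^*\alpha=e^{-4\pi i/3}\alpha$. The map $\sigma$ of $E_2$ has the same eigenvalue on $1$-forms and also fixes the origin. Hence $(E,\sigma_E)\cong(E_2,\sigma)$. Taking $w$ to be a suitable constant multiple of $v^2$ identifies $(\{z\neq0\},\Omega_Z)$ with $(\E(2/3,\sigma),\Omega_0)$.

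The map $\mu$ acts on $E$ without fixed points and commutes with $\sigma_E$, so it is translation by a $\sigma_E$-fixed point. The map $\iota$ fixes the origin and changes the sign of $\alpha$. The map $\nu$ is $v\mapsto-v$.

Take $\omega'=c\,\omega_{FS}+\frac i2dz\wedge d\overline z$, with $c$ chosen so that the fibres have the area of $E_2$. This form is $H$-invariant. On $\C^*\times E$, the pullback of $\omega_{FS}$ differs from $\omega_{FS}|_E$ by $\ddb$ of the smooth function
$$\log\frac{|a_0|^2+|v|^2(|a_1|^2+|a_2|^2)}{|a_0|^2+|a_1|^2+|a_2|^2}.$$
The form $c\,\omega_{FS}|_E$ is $\ddb$-cohomologous to the flat form on $E$. The forms $\frac i2dz\wedge d\overline z$ and $\frac i2dw\wedge d\overline w$ have global potentials. After averaging over the deck group, we get $\omega'=\omega_0+\ddb\phi$ on $\{z\neq0\}$. Proposition \ref{prop blocks} now applies.
\end{proof}

In accordance with \eqref{equ nonsplit}, define
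$$X=(E_1\times Z)/\Z_3,$$
where the generator translates $E_1$ and acts on $Z$ by $\mu^{\pm1}$. The action is free and preserves the product Calabi-Yau structure. So $X$ is an ALG Calabi-Yau $3$-fold with the end of $\E(2/3,\sigma)$, and its fibre is $Y$ or $Y'$.

For \eqref{equ rho} put $\tau=(-1,\iota\nu^k)$, and for \eqref{equ rho prime} put $\tau=(1,\nu^k)$. These maps normalize the $\Z_3$-action, preserve the Calabi-Yau structure, and induce the required model symmetries. We have obtained two gluing configurations over $B_1$.

Denote the resulting manifolds by $M_1$ and $M_1'$, and their $5$-fold covers over $B_5$ by $M_5$ and $M_5'$. In the primed case, all the identifications are trivial on the circle $\R/\Z\subset Y'$. Hence
\begin{equation}\label{equ product}
M_1'=S^1\times N_1,\qquad M_5'=S^1\times N_5
\end{equation}
as smooth manifolds.

The function $z$ extends the bundle projection to a continuous map $\operatorname{pr}:M_1\to B_1$. The zero section of the torus bundle extends to a section of $\operatorname{pr}$, by the $\tau$-invariant curve $\{0\}\times\{[0:1:-1]\}\times\C$. The same holds for $M_1'$ and for the covers.

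\subsection{A $K3$ bundle}\label{sect K3}

Realize the $E_8$ lattice as $D_8$ together with the vectors in $(\frac12+\Z)^8$ whose coordinate sum is odd. Let $A_4$ permute the first four and the last four coordinates simultaneously. An invariant vector has the form $(a,a,a,a,b,b,b,b)$. Its coordinate sum is even, so it is integral and its norm is divisible by $4$. Thus no root is invariant.

Let $\mathsf U$ be the hyperbolic plane, and let $A_4$ act on $\Z^3$ by rotations. We obtain an action on the $K3$ lattice
$$(\mathsf U\otimes\Z^3)\oplus E_8(-1)^2$$
with no invariant root. Over $\R$ it is $\R^4\oplus(V\otimes\R^{1,5})$, where $V$ is the rotation representation and $\R^4$ is trivial. Every root has a nonzero component in the second summand. So for a generic positive vector $e\in\R^{1,5}$, the positive $3$-plane $V\otimes e$ is orthogonal to no root.

By the Torelli theorem and the surjectivity of the period map \cite[12.K]{Besse}, this plane is the space of self-dual harmonic forms of a hyper-K\"ahler $K3$ surface $Y$, and $A_4$ acts on $Y$ by isometries. Composing with $\Ad\eta:\pi\to A_4$ gives a flat $K3$ bundle over the regular part of $O$. The longitude acts trivially.

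The meridian acts by a non-symplectic automorphism $\sigma$ of order $3$. The orthogonal complement of its invariant lattice is $(\mathsf U\otimes A_2)\oplus A_2(-1)^4$. So the invariant lattice has rank $10$, and its discriminant group has order $3^6$. By the classification of Artebani-Sarti \cite{AS}, the fixed locus consists of one rational curve and four points.

Let $X$ be the crepant resolution of $(\C\times Y)/\langle\sigma\rangle$. The resolution map is projective and has compact exceptional set, so $X$ has a K\"ahler form equal to $\omega_0$ near infinity. Proposition \ref{prop blocks} makes $X$ a block of angle $2\pi/3$; these are the manifolds of \cite{Wang}. With $\tau=\mathrm{id}$ we obtain a gluing configuration over $O$. Call the resulting manifold $M_{K3}$.

\section{Topology and table of examples}\label{sect top}
\subsection{Fundamental group}

\begin{lem}\label{lem pi1}
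We have $\pi_1(M_1)=\Z_5$ and $\pi_1(M_1')=\Z\times\Z_5$. The manifolds $M_5$, $N_5$ and $M_{K3}$ are simply connected.
\end{lem}

\begin{proof}
In each case $M^\circ$ is the complement of a set of codimension two, so $\pi_1(M^\circ)\to\pi_1(M)$ is onto.

For $M_1$, the zero section gives $\pi_1(M^\circ)=\Lambda\rtimes\Pi$. The meridian $m$ and the subgroup $\Lambda_2$ are represented by loops in the simply connected surface $\{0\}\times Z$. They therefore become trivial in $M_1$. The normal closure of $\Lambda_2$ contains
$$\qi-\qj,\qquad\qj-\qk,\qquad\qi(\qj-\qk)=\qj+\qk,\qquad\qi(\qi-\qj)=-1-\qk,$$
and these vectors generate $\Lambda$. So $\pi_1(M_1)$ is a quotient of $\Pi/\langle\langle m\rangle\rangle=\pi_1(B_1)=\Z_5$. The section shows that the two groups are equal.

For $M_1'$, the normal closure of $\Lambda_2$ contains $\Ad(\qj)(\qj-\qk)=\qj+\qk$, and hence all of $D_3$. The same argument, together with \eqref{equ product}, gives $\pi_1(N_1)=\Z_5$.

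For $M_{K3}$ we have $\pi_1(M^\circ)=\pi$, which is normally generated by $t$. Let $y_0$ be a fixed point of $\sigma$. The proper transform of $(\C\times\{y_0\})/\Z_3$ contains a disc whose boundary represents $t$. So the fundamental group is trivial.
\end{proof}

\subsection{Betti numbers}

Let $B$ be $B_1$ or $B_5$, with singular set $L$ and inclusion $\jmath:B\setminus L\to B$. For a local system $\mathcal V$ on $B\setminus L$ with finite monodromy group $G$, put
$$\bH^k(B;\mathcal V)=H^k(B;\jmath_*\mathcal V).$$
If $\widehat B\to B$ is the associated branched $G$-cover, this space equals $(H^k(\widehat B)\otimes\mathcal V)^G$. Since $\widehat B$ is a closed oriented $3$-manifold, we have the following.
\begin{itemize}
\item $\bH^0$ is the space of monodromy invariants.
\item $\bH^1$ consists of the classes in $H^1(\pi_1(B\setminus L);\mathcal V)$ that restrict to zero on every meridian.
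\item For real $\mathcal V$, the spaces $\bH^k$ and $\bH^{3-k}$ have the same dimension.
\end{itemize}

The next lemma says that the block adds no cohomology.

\begin{lem}\label{lem Leray}
For $M=M_1,M_5,M_1',M_5'$, there is a spectral sequence converging to $H^*(M)$ with
$$E_2^{a,b}=\bH^a\big(B;H^b(\text{\rm fibre})\big).$$
\end{lem}

\begin{proof}
The surface $Z$ is homotopy equivalent to its central fibre, and $\mu$ permutes the three lines cyclically. So $H^*(Z)^\mu$ is spanned by $1$ and the K\"ahler class. It restricts isomorphically onto $H^0(E_2)\oplus H^2(E_2)=H^*(E_2)^\sigma$.

Translations act trivially on $H^*(E_1)$. Hence restriction to a smooth fibre is an isomorphism
$$H^*(X)=H^*(E_1)\otimes H^*(Z)^\mu\longrightarrow H^*(\text{fibre})^\sigma.$$
The preimage under $\operatorname{pr}$ of a small ball centred on $L$ is homotopy equivalent to $X$. It follows that $R^b\operatorname{pr}_*\R=\jmath_*H^b(\text{fibre})$, and we take the Leray spectral sequence.
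\end{proof}

Define three real representations of $\Pi$:
\begin{itemize}
\item $V=\operatorname{Im}\HH$, with the action $\Ad\eta$;
\item $U=P_2$, with the action $\Ad q^{\deg}$;
\item $W=\HH$, with the action \eqref{equ rho}.
\end{itemize}
Splitting the $2$-forms into self-dual and anti-self-dual parts, we get
\begin{align}
H^1(Y)\cong H^3(Y)&\cong W,& H^2(Y)&\cong V\oplus\R\oplus U,\label{equ HY}\\
H^1(Y')&\cong\R\oplus V,& H^2(Y')&\cong V\oplus V.\label{equ HY prime}
\end{align}

\begin{prop}\label{prop twisted}
For $B=B_1$ and $B=B_5$, the spaces $\bH^k(B;U)$ and $\bH^k(B;W)$ vanish for all $k$. The spaces $\bH^k(B;V)$ have dimensions $0,1,1,0$ for $k=0,1,2,3$.
\end{prop}

The proof is in the Appendix.

\subsection{Table of examples and proof of the main results}

\begin{proof}[Proof of Theorem \ref{Thm small}]
By Theorem \ref{Thm gluing} and Lemma \ref{lem pi1}, the manifold $M_1$ has metrics with holonomy $G_2$, and $M_5$ is its universal cover. Both bases are rational homology spheres. By \eqref{equ HY} and Proposition \ref{prop twisted}, the nonzero terms of total degree at most $3$ in Lemma \ref{lem Leray} are, for either manifold,
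$$E_2^{0,0},\qquad E_2^{0,2}=\bH^0(B;\R),\qquad E_2^{3,0}=H^3(B),\qquad E_2^{1,2}=\bH^1(B;V).$$
Each is one-dimensional. Since the row $b=1$ vanishes, the only possible differential involving these terms is $d_3:E_3^{0,2}\to E_3^{3,0}$. It is zero, because the section makes $\operatorname{pr}^*$ injective on $H^3(B)$. Hence $b^2=1$ and $b^3=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor CY}]
Theorem \ref{Thm gluing} gives a torsion-free $G_2$-structure on $M_1'$, whose fundamental group is $\Z\times\Z_5$. By the Cheeger-Gromoll theorem \cite{CG}, the universal cover is a Riemannian product $\R\times N$, with $N$ compact and simply connected.

The $G_2$-structure induces a parallel $SU(3)$-structure on $N$. The holonomy is all of $SU(3)$, since otherwise $N$ would have a flat de Rham factor. So $h^{2,0}(N)=0$, and $N$ is projective. The subgroup $\Z_5$ acts trivially on $\R$, and hence freely and holomorphically on $N$.

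By \eqref{equ product}, the manifold $N$ is homotopy equivalent to $N_5$. By \eqref{equ HY prime} and Proposition \ref{prop twisted}, the only nonzero term of total degree $2$ for $M_5'$ is $E_2^{1,1}=\bH^1(B_5;V)$. Thus $b^2(N)=b^2(M_5')\leq1$. Since $N$ is K\"ahler, $h^{1,1}(N)=1$.

Finally, $N_5$ is a union of a $T^3$-bundle and mapping tori, which meet along $T^3$-bundles. Its Euler characteristic is therefore $0$, and so $h^{2,1}(N)=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor K3}]
The holonomy is $G_2$ by Theorem \ref{Thm gluing} and Lemma \ref{lem pi1}. Write $O=T^3/A_4$. Then $M_{K3}$ is a resolution of $(T^3\times Y)/A_4$, whose singular set is $S^1\times\operatorname{Fix}(\sigma)$.

We have $H^1(T^3)\cong H^2(T^3)\cong V$ and $H^2(Y)\cong\R^4\oplus V^{\oplus6}$. Taking invariants, the orbifold has $b^2=4$ and $b^3=1+6=7$.

The exceptional set of $X$ consists of two rational ruled surfaces over the fixed curve and four projective planes over the fixed points. By the usual Mayer-Vietoris count for such resolutions \cite[Chapter 12]{Joyce}, each of these six simply connected divisors, multiplied by $S^1$, adds one to both $b^2$ and $b^3$. The result is $(10,13)$.
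\end{proof}

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
Manifold & Base & Angle & Fibre & Holonomy & $\pi_1$ & $b^2$ & $b^3$\\ \hline
$M_5$ & $S^3$ & $4\pi/3$ & $T^4$ & $G_2$ & $1$ & $1$ & $2$\\ \hline
$M_1$ & $L(5,2)$ & $4\pi/3$ & $T^4$ & $G_2$ & $\Z_5$ & $1$ & $2$\\ \hline
$N_5\simeq N$ & $S^3$ & $4\pi/3$ & $T^3$ & $SU(3)$ on $N$ & $1$ & $1$ & $4$\\ \hline
$M_{K3}$ & $S^3$ & $2\pi/3$ & $K3$ & $G_2$ & $1$ & $10$ & $13$\\ \hline
\end{tabular}
\end{center}

\section{Appendix: proof of Proposition \ref{prop twisted}}

None of $U,V,W$ has a nonzero vector fixed by $\Pi'$. Indeed, $m\in\Pi'$ fixes no nonzero vector of $U$. The group $F\cap\Pi'$ has index dividing $5$ in $F$, so it maps onto the quaternion group, which fixes no nonzero vector of $V$ or $W$. Thus $\bH^0=0$. By duality, it remains to compute $\bH^1$.

Let $\psi$ run over the five characters of $\Pi/\Pi'=\Z_5$. They satisfy $\psi(m)=1$, and
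\begin{equation}\label{equ characters}
\bH^1(B_5;\mathcal V)\otimes\C=\bigoplus_\psi\bH^1(B_1;\mathcal V\otimes\psi).
\end{equation}
Cocycles satisfy $u(gh)=u(g)+g\,u(h)$. We use two elementary facts.

First, if a $\Pi$-module $\mathcal V$ has $\mathcal V^F=0$, then restriction gives $H^1(\Pi;\mathcal V)=H^1(F;\mathcal V)^m$.

Second, a cocycle $u$ for a character $\delta$ of $F$ satisfies
\begin{equation}\label{equ commutator}
u([a,b])=(1-\delta(b))\,u(a)+(\delta(a)-1)\,u(b).
\end{equation}
If $\delta\neq1$, it follows that $u\mapsto u(l)$ is an isomorphism $H^1(F;\delta)\to\C$.

Suppose now that $\mathcal V|_F$ is a sum of nontrivial characters. Since $m$ commutes with $l$, the two facts give an isomorphism
\begin{equation}\label{equ longitude}
H^1(\Pi;\mathcal V)\longrightarrow\mathcal V^m,\qquad[u]\longmapsto u(l).
\end{equation}

\subsection{The representation $U$}

The complexification of $U$ is the sum of two characters. They are trivial on $F$ and send $m$ to $\zeta^{\pm1}$. For $\psi\neq1$, \eqref{equ longitude} gives $H^1(\Pi;U\otimes\psi)=0$.

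For $\psi=1$, the eigenvalues of $m$ on $H^0(F;U)$ are $\zeta^{\pm1}$. Those on $H^1(F;U)$ have modulus $\big(\frac{3\pm\sqrt5}{2}\big)^2$. None of them equals $1$, so $H^1(\Pi;U)=0$.

\subsection{The representation $W$}

Let $W_5=\Lambda/5\Lambda$, the quaternion algebra over $\mathbb F_5$. The longitude acts by $-1$. Hence $W_5^F=0$, and each class in $H^1(F;W_5)$ has a unique representative with $u(l)=0$. The elements $x$ and $y$ act by left multiplication by $\qj$ and $\qi$, so this condition reads
$$(1+\qi)\,u(x)+(1+\qj)\,u(y)=0.$$
Thus $u\mapsto u(y)$ identifies $H^1(F;W_5)$ with $W_5$. For such a cocycle,
$$u(tyt^{-1})=u(y)+\qi\,u(x)=\Big(1-\tfrac12(1+\qi)(1+\qj)\Big)u(y)=-q\,u(y).$$

The element $t$ acts on $W_5$ by $\Ad q$. So $t^{-1}$ acts on $H^1(F;W_5)$ by
$$u(y)\longmapsto q^{-1}\,u(tyt^{-1})\,q=-u(y)\,q.$$
Hence $m^{-1}$ acts by right multiplication by $q^2$. The quaternion $q^2-1$ has norm $3$, so it is invertible modulo $5$. Therefore $H^1(\Pi;W_5)=0$.

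The module $\mathbb F_5[\Z_5]$ has a filtration with trivial quotients. By Shapiro's lemma, $H^1(\Pi';W_5)=0$ as well. Thus the finitely generated group $H^1(\Pi';\Lambda)$ is divisible by $5$, and so it is finite. It follows that $H^1(\Pi';W)=0$, and by transfer $H^1(\Pi;W)=0$.

\subsection{The representation $V$}

The restriction $V|_F$ is the sum of the three nontrivial characters $\epsilon:F\to\{\pm1\}$. So \eqref{equ longitude} applies to each $V\otimes\psi$. It shows that $H^1(\Pi;V\otimes\psi)$ is one-dimensional and is detected by $u(l)$. We must decide whether its generator vanishes on the meridian.

For $\psi=1$ it does. Choose the origin of $\R^3$ on the axis of $m$. The translation part of the Euclidean holonomy is then a cocycle with $u(m)=0$ and $u(l)\neq0$. Hence $\dim\bH^1(B_1;V)=1$.

Now let $\psi\neq1$, and let $u$ be a cocycle with values in $V\otimes\psi$ such that $u(m)=0$. By \eqref{equ characters} and \eqref{equ longitude}, it remains to prove that $u(l)=0$.

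Since $m^3$ acts trivially on $V\otimes\psi$, we have
\begin{equation}\label{equ periodic}
u(m^3gm^{-3})=u(g)\qquad\text{for all }g\in F.
\end{equation}
Restrict $u$ to $F$ and replace it by one of its three components. It is then a scalar cocycle for a character $\epsilon\psi$, and it still satisfies \eqref{equ periodic}.

Define $g_0=y$, $g_1=x$ and $g_{n+2}=tg_nt^{-1}$. The relations of $\pi$ give
$$g_{n+2}=g_ng_{n+1},\qquad[g_n,g_{n+1}]=l^{(-1)^{n+1}}.$$
Put $c_n=\psi(g_n)$, $\epsilon_n=\epsilon(g_n)$ and $f_n=\epsilon_nc_n$.

The $c_n$ are fifth roots of unity with $c_{n+2}=c_nc_{n+1}$. They also satisfy $c_{n+4}=c_n$, because $g_{n+4}=mg_nm^{-1}$. These relations imply
$$c_n^2=c_{n-1},\qquad c_{n+2}=c_n^{-1},\qquad c_n\neq1.$$
In particular $f_n\neq1$. The pair $(\epsilon_n,\epsilon_{n+1})$ has period $3$ and runs through the three pairs of signs other than $(1,1)$.

Put $p_n=u(g_n)/(f_n-1)$. By \eqref{equ commutator},
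$$p_{n+1}-p_n=\frac{(-1)^{n+1}u(l)}{(f_n-1)(f_{n+1}-1)}.$$
By \eqref{equ periodic}, $p_{12}=p_0$. Hence $S\cdot u(l)=0$, where
$$S=\sum_{n=0}^{11}\frac{(-1)^{n+1}}{(f_n-1)(f_{n+1}-1)}.$$

We evaluate $S$ by summing first over the three values of $n$ in each residue class modulo $4$. Put $b_n=1/(c_n-1)$. Then
$$\frac1{c_n-1}+\frac1{-c_n-1}=\frac2{c_n^2-1}=2b_{n-1}.$$
The sum of $(f_n-1)^{-1}(f_{n+1}-1)^{-1}$ over all four pairs of signs would be $4b_{n-1}b_n$. The omitted pair $(1,1)$ accounts for $b_nb_{n+1}$. Therefore
$$S=\sum_{n=0}^3(-1)^{n+1}\big(4b_{n-1}b_n-b_nb_{n+1}\big)=5\sum_{n=0}^3(-1)^nb_nb_{n+1}=5(b_0-b_2)(b_1-b_3).$$
This is nonzero, because $c_{n+2}=c_n^{-1}\neq c_n$. So $u(l)=0$, and $\bH^1(B_1;V\otimes\psi)=0$ for $\psi\neq1$. This proves Proposition \ref{prop twisted}. \qed

\begin{thebibliography}{99}
\bibitem{AS} M.~Artebani, A.~Sarti, \emph{Non-symplectic automorphisms of order 3 on K3 surfaces}, Math. Ann. 342 (2008).
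\bibitem{Besse} A.~Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{Braun} V.~Braun, \emph{The 24-cell and Calabi-Yau threefolds with Hodge numbers (1,1)}, J. High Energy Phys. (2012).
\bibitem{CCM} P.~Candelas, A.~Constantin, C.~Mishra, \emph{Calabi-Yau threefolds with small Hodge numbers}, arXiv:1602.06303.
\bibitem{CG} J.~Cheeger, D.~Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).
\bibitem{CVZ} G.~Chen, J.~Viaclovsky, R.~Zhang, \emph{Collapsing Ricci-flat metrics on elliptic K3 surfaces}, Comm. Anal. Geom. 28 (2020).
\bibitem{CPS} S.-K.~Chiu, D.~Platt, C.~Spicer, \emph{Nowhere-vanishing harmonic 1-forms on real loci of K3-fibred Calabi-Yau 3-folds}, arXiv:2606.31224.
\bibitem{CHNP} A.~Corti, M.~Haskins, J.~Nordstr\"om, T.~Pacini, \emph{$G_2$-manifolds and associative submanifolds via semi-Fano 3-folds}, Duke Math. J. 164 (2015).
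\bibitem{Donaldson} S.~Donaldson, \emph{Adiabatic limits of co-associative Kovalev-Lefschetz fibrations}, in Algebra, Geometry, and Physics in the 21st Century, Birkh\"auser, 2017.
\bibitem{Dunbar} W.~Dunbar, \emph{Geometric orbifolds}, Rev. Mat. Univ. Complut. Madrid 1 (1988).
\bibitem{HHN} M.~Haskins, H.-J.~Hein, J.~Nordstr\"om, \emph{Asymptotically cylindrical Calabi-Yau manifolds}, J. Differential Geom. 101 (2015).
\bibitem{HeinThesis} H.-J.~Hein, \emph{On gravitational instantons}, Ph.D. thesis, Princeton University, 2010.
\bibitem{HeinJAMS} H.-J.~Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. 25 (2012).
\bibitem{Joyce} D.~Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.
\bibitem{JK} D.~Joyce, S.~Karigiannis, \emph{A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi-Hanson spaces}, J. Differential Geom. 117 (2021).
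\bibitem{Kovalev} A.~Kovalev, \emph{Twisted connected sums and special Riemannian holonomy}, J. Reine Angew. Math. 565 (2003).
\bibitem{Lee} N.-H.~Lee, \emph{Updates on Calabi-Yau manifolds from pairs of non-compact Calabi-Yau manifolds}, arXiv:2608.07694.
\bibitem{Nordstrom} J.~Nordstr\"om, \emph{Extra-twisted connected sum $G_2$-manifolds}, Ann. Global Anal. Geom. (2023).
\bibitem{TY} G.~Tian, S.-T.~Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. 3 (1990).
\bibitem{Wang} Y.~Wang, \emph{Ricci-flat manifolds of generalized ALG asymptotics}, arXiv preprint, December 2022.
\end{thebibliography}

\end{document}
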